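\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.24in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bdel}{\bar\partial}
\newcommand{\bBox}{\overline\Box}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\rank}{\operatorname{rank}}
\title[Euler characteristic of convex projective manifolds]{A short proof of the sign of the Euler characteristic\\of convex projective manifolds}
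\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tamburelli proved that a closed properly convex real projective
$4$-manifold $M$ has $\chi(M)\geq0$, by identifying $10\chi(M)$ with
the dimension of a flat cohomology group. We give a short proof that
avoids the Cheng--Yau theorem. It rests on one integration by parts
on $M\times S^1$, and it yields the larger vanishing range
$H^q(M;\Lambda^pE^*)=0$ for $q<\min(p,n+1-p)$, where $n=\dim M$ and
$E$ is the holonomy bundle. As a result, the Chern--Hopf--Thurston
conjecture holds for closed properly convex projective manifolds of
every even dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

According to the Chern--Hopf--Thurston conjecture, the inequality
\begin{equation}\label{eq:Hopf}
 (-1)^m\chi(M)\geq0
\end{equation}
should hold whenever $M$ is closed, aspherical, and of dimension $2m$.
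Classical cases include nonpositively curved Riemannian $4$-manifolds
\cite{Chern} and K\"ahler hyperbolic manifolds \cite{Gromov}. For
convex projective manifolds the question is raised by
Riolo--Seppi--Slavich \cite{RSS} and by Bucher--Francaviglia--Rago
\cite{BFR}. Tamburelli \cite{Tam} answered it in dimension four,
through a vanishing theorem for flat cohomology. The four-dimensional
inequality is also a consequence of the Singer conjecture in that
dimension, a proof of which is announced in \cite{OpenAI}.

This note gives a simpler proof of the two main theorems of
\cite{Tam}. Throughout, $M=\Omega/\Gamma$ is a closed properly convex
projective $n$-manifold: $\Omega$ is a bounded convex domain in an
affine chart of $\RP^n$, and $\Gamma$ is a group of projective
transformations whose action on $\Omega$ is free, properly
discontinuous, and cocompact. We write $E\to M$ for the flat bundle of
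rank $n+1$ obtained by lifting $\Gamma$ to matrices of determinant
$\pm1$ that preserve the cone over $\Omega$. The argument needs no
orientation and is the same in all even dimensions.

\begin{maintheorem}\label{thm:euler}
Every closed properly convex real projective manifold $M$ of
dimension $2m$ satisfies
\begin{equation}\label{eq:chi}
 (-1)^m\binom{2m+1}{m}\chi(M)=\dim_\R H^m(M;\Lambda^mE^*),
\end{equation}
and hence \eqref{eq:Hopf}. In dimension four,
$10\chi(M)=\dim_\R H^2(M;\Lambda^2E^*)\geq0$.
\end{maintheorem}

The case $m=2$ is the main theorem of \cite{Tam}. To our knowledge,
the cases $m\geq3$ are new.

\subsection*{Vanishing of flat cohomology}

Let $N=n+1$ and $F_p=\Lambda^pE^*$. We keep Tamburelli's strategy,
which is to show that the cohomology of one of these bundles lives
only in the middle degree.

\begin{maintheorem}\label{thm:vanishing}
For every closed properly convex real projective $n$-manifold $M$
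and every $0\leq p\leq N$,
\[
 H^q(M;F_p)=0\quad\text{unless}\quad
 \min(p,N-p)\leq q<\max(p,N-p).
\]
\end{maintheorem}

Since $p(N-p)/N\leq\min(p,N-p)$, this contains the vanishing for
$q<p(N-p)/N$ proved in \cite{Tam}.

The proof in \cite{Tam} starts from the Cheng--Yau solution of a
Monge--Amp\`ere equation on the cone over $\Omega$. For the resulting
metric, Akagawa \cite{Akagawa} found an identity between the two
Laplacians on double forms. That identity is then transported to $M$
by separating the radial variable and constructing auxiliary bundles
and operators.

We remove both the nonlinear equation and the passage to operators on
$M$. The equation serves to control a first-order term that comes from
the Riemannian volume. If one integrates against a different measure,
that term has the required form for any logarithmically homogeneous
potential with positive definite Hessian, and such a potential is given
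by an explicit integral. The passage to $M$ is avoided by doing Hodge
theory on a compact quotient $X\cong M\times S^1$ of the cone. There we
twist the two differentials by $w\theta$, where $w\in\R$ and $\theta$
is a closed one-form of unit length. In bidegree $(p,q)$ their
Laplacians satisfy
\begin{equation}\label{eq:intro}
 \bBox_w=\Box_w+(N-2w)(p-q)\id.
\end{equation}
Cohomology with coefficients in $F_p$ is represented by the kernel of
$\bBox_p$. Testing \eqref{eq:intro} on this kernel, with $w=q$, gives
Theorem \ref{thm:vanishing}. The only analytic theorem used is the
Hodge theorem on a closed manifold.

Most of the tools are classical. The potential comes from the
characteristic function of Koszul and Vinberg \cite{Koszul,Vinberg},
and the affine manifold $X$ goes back to Benz\'ecri \cite{Benzecri}.
Hodge theory and the K\"ahler-type identities for double forms on
Hessian manifolds are due to Shima \cite{Shima} and Akagawa
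\cite{Akagawa}; our proof of these identities expresses their
dual-connection argument in dual coordinates. The derivation of
\eqref{eq:intro} follows Akagawa's derivation of the case $w=0$ for
the Cheng--Yau metric, which is also presented in \cite{Tam}. The twist
is Witten's deformation \cite{Witten}, and the use of a potential with
bounded gradient is in the spirit of \cite{DF,Gromov}. What we add is
the choice of measure and the comparison of the weights $w=p$ and
$w=q$.

\subsection*{Organization of the paper}

The manifold $X$, its metric, and its measure are introduced in
Section~\ref{sec:cone}. The integration by parts is carried out in
Section~\ref{sec:double}. Identity \eqref{eq:intro} and Theorem
\ref{thm:vanishing} are proved in Section~\ref{sec:Bochner}, and
Theorem \ref{thm:euler} in Section~\ref{sec:euler}.

\section{The cone and its compact quotient}\label{sec:cone}

\subsection{The holonomy bundle}

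Let $\C\subset V=\R^N$ be one of the two open convex cones over
$\Omega$. A matrix representing an element of $\Gamma$ sends $\C$ to
$\pm\C$, so exactly one representative preserves $\C$ and has
determinant $\pm1$. These representatives form a group, which we
identify with $\Gamma$. Then $E=(\Omega\times V)/\Gamma$. For oriented
$M$, this is the bundle considered in \cite{Tam}.

We denote by $x^1,\ldots,x^N$ the linear coordinates on $V$, by $D$
the flat connection, and by $H=\sum_ix^i\,\partial/\partial x^i$ the
Euler field.

\subsection{The characteristic function}

Because $\Omega$ is bounded in an affine chart, the dual cone
$\C^*=\{\xi\in V^*:\xi>0\text{ on }\overline\C\setminus\{0\}\}$ is
open and nonempty. For $x\in\C$ set
\[
 \phi(x)=\frac1N\log\int_{\C^*}e^{-\xi(x)}\,\dd\xi .
\]

\begin{lemma}\label{lem:potential}
The function $\phi$ is smooth, its Hessian $g=D\dd\phi$ is positive
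definite, and every $A\in\GL(V)$ with $A\C=\C$ satisfies
\begin{equation}\label{eq:equivariance}
 \phi(Ax)=\phi(x)-\tfrac1N\log|\det A|.
\end{equation}
In particular, $\phi$ is $\Gamma$-invariant and
$\phi(tx)=\phi(x)-\log t$ for $t>0$.
\end{lemma}

\begin{proof}
If $\C$ contains the Euclidean ball of radius $c$ about $x$, then
$\xi(x)\geq c|\xi|$ on $\C^*$. So the integral converges and may be
differentiated under the integral sign. Doing this twice shows that
$Ng_x(v,v)$ is the variance of $\xi(v)$ for the probability measure
proportional to $e^{-\xi(x)}\dd\xi$ on $\C^*$. It is positive for
$v\neq0$, since $\C^*$ is open. The substitution
$\xi\mapsto\xi\circ A$ gives \eqref{eq:equivariance}.
\end{proof}

Put $\theta=-\dd\phi$, and write $\phi_i=\partial\phi/\partial x^i$.
Homogeneity gives $\sum_ix^i\phi_i=-1$, and one more derivative gives
$\sum_ix^ig_{ij}=-\phi_j$. In other words,
\begin{equation}\label{eq:theta}
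 \theta=g(H,\cdot),\qquad\theta(H)=1.
\end{equation}

\subsection{The compact quotient and its measure}

Define a smooth positive density on $\C$ by
\begin{equation}\label{eq:mu}
 \mu=e^{-N\phi}\det(g_{ij})\,\dd x^1\cdots\dd x^N.
\end{equation}
By \eqref{eq:equivariance}, a linear automorphism $A$ of $\C$
preserves $\theta$ and $g$. It also preserves $\mu$, because pullback
by $A$ multiplies the three factors in \eqref{eq:mu} by $|\det A|$,
$|\det A|^{-2}$, and $|\det A|$.

Let $\tau(x)=2x$ and
\[
 X=\C/(\Gamma\times\langle\tau\rangle).
\]
The map $x\mapsto([x],\phi(x))$ is a diffeomorphism
$\C\to\Omega\times\R$, and it identifies $X$ with the closed manifold
$M\times\R/(\log2)\mathbb Z$. Let $\pi:X\to M$ be the projection.
The objects $D,H,g,\theta,\mu$ all descend to $X$, while $\phi$ and
the coordinates $x^i$ are defined locally there.

\section{Double forms and the K\"ahler identities}\label{sec:double}

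\subsection{Double forms}

Let $\A^{p,q}$ be the space of smooth sections of
$\Lambda^pT^*X\otimes\Lambda^qT^*X$. The metric $g$ induces the usual
pointwise inner product, and we set
\[
 (\omega,\eta)=\int_X\langle\omega,\eta\rangle\,\mu .
\]
A star denotes the formal adjoint for this product.

We write $\varepsilon(\xi)$ and $\iota(Z)$ for wedge product and
contraction in the first factor, and $\bar\varepsilon(\xi)$ and
$\bar\iota(Z)$ for the same operations in the second. No signs are
inserted between the factors, so these barred operators commute with
the unbarred ones. With the notation $\{P,Q\}=PQ+QP$,
\[
 \{\varepsilon(\xi),\iota(Z)\}=\xi(Z)\id,\qquad
 \varepsilon(\xi)^*=\iota(\xi^\sharp),
\]
and likewise with bars. Let $D_i$ differentiate the coefficients in
the frame $\dd x^I\otimes\dd x^J$ with respect to $x^i$, and define
\[
 \partial=\sum_i\varepsilon(\dd x^i)D_i,\qquad
 \bdel=\sum_i\bar\varepsilon(\dd x^i)D_i,\qquad
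 \Lambda=\sum_{i,j}g^{ij}\,
 \iota\Bigl(\frac{\partial}{\partial x^i}\Bigr)
 \bar\iota\Bigl(\frac{\partial}{\partial x^j}\Bigr).
\]
These expressions are unchanged by linear changes of coordinates, so
they define operators on $X$ as well as on $\C$. Since the $D_i$
commute, $\partial\bdel=\bdel\partial$. For an ordinary differential
form $\alpha$,
\begin{equation}\label{eq:ordinary}
 \partial(\alpha\otimes\dd x^J)=\dd\alpha\otimes\dd x^J,\qquad
 \bdel(\dd x^I\otimes\alpha)=\dd x^I\otimes\dd\alpha.
\end{equation}

\subsection{The adjoints in dual coordinates}

\begin{lemma}\label{lem:Kahler}
The adjoints of $\bdel$ and $\partial$ are
\[
 \bdel^*=-\{\Lambda,\partial\}-N\bar\iota(H),\qquad
 \partial^*=-\{\Lambda,\bdel\}-N\iota(H).
\]
\end{lemma}

\begin{proof}
Exchanging the two factors is an isometry that commutes with
$\Lambda$, so it suffices to prove the first formula. The statement is
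local. The functions $y_j=\phi_j$ have Jacobian matrix $(g_{ij})$ and
therefore form a second system of local coordinates. From
$\dd y_j=\sum_ig_{ij}\dd x^i$ we get
\[
 \langle\dd x^i,\dd y_j\rangle=\delta^i_j,\qquad
 (\dd y_j)^\sharp=\frac{\partial}{\partial x^j},\qquad
 (\dd x^j)^\sharp=\frac{\partial}{\partial y_j}.
\]
Together with \eqref{eq:theta} and \eqref{eq:mu}, this gives
\begin{equation}\label{eq:dual}
 \Lambda=\sum_j\iota\Bigl(\frac{\partial}{\partial y_j}\Bigr)
 \bar\iota\Bigl(\frac{\partial}{\partial x^j}\Bigr),\qquad
 \frac{\partial\phi}{\partial y_j}=-x^j,\qquad
 \mu=e^{-N\phi}\,\dd y_1\cdots\dd y_N.
\end{equation}

By linearity it is enough to consider $\omega=fu$, where $f$ is a
function and $u=\dd y_I\otimes\dd x^J$. Put
$u_j=\bar\iota(\partial/\partial x^j)u$. By \eqref{eq:ordinary},
\[
 \partial(fu)=\sum_k\frac{\partial f}{\partial y_k}\,
 \varepsilon(\dd y_k)u.
\]
The operator $\Lambda$ has constant coefficients in the frame
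$\dd y_I\otimes\dd x^J$, so the same formula holds with $\Lambda u$ in
place of $u$. Hence
\begin{equation}\label{eq:anticommutator}
 \{\Lambda,\partial\}\omega
 =\sum_k\frac{\partial f}{\partial y_k}\,
   \{\Lambda,\varepsilon(\dd y_k)\}u
 =\sum_j\frac{\partial f}{\partial y_j}\,u_j.
\end{equation}

Now take a test form $\eta=hv$, where $h$ has compact support in the
chart and $v=\dd x^K\otimes\dd y_L$. By \eqref{eq:ordinary},
$\bdel\eta=\sum_j(\partial h/\partial y_j)\,\bar\varepsilon(\dd y_j)v$.
The inner products
$\langle\bar\varepsilon(\dd y_j)v,u\rangle=\langle v,u_j\rangle$ are
constant, because $\langle\dd x^i,\dd y_j\rangle=\delta^i_j$.
Integrating by parts in $y_j$ and using \eqref{eq:dual}, we find
\begin{align*}
 (\bdel\eta,\omega)
 &=\sum_j\langle v,u_j\rangle\int
   \frac{\partial h}{\partial y_j}\,f\,e^{-N\phi}\,
   \dd y_1\cdots\dd y_N\\
 &=-\sum_j\langle v,u_j\rangle\int
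   h\Bigl(\frac{\partial f}{\partial y_j}+Nx^jf\Bigr)\mu .
\end{align*}
By \eqref{eq:anticommutator}, the last expression is
$-\bigl(\eta,\{\Lambda,\partial\}\omega+N\bar\iota(H)\omega\bigr)$.
\end{proof}

\section{A twisted Bochner identity}\label{sec:Bochner}

\subsection{The twisted Laplacians}

For $w\in\R$ define
\[
 \partial_w=\partial+w\,\varepsilon(\theta),\qquad
 \bdel_w=\bdel+w\,\bar\varepsilon(\theta),
\]
and let $\Box_w=\{\partial_w,\partial_w^*\}$ and
$\bBox_w=\{\bdel_w,\bdel_w^*\}$. Locally,
\begin{equation}\label{eq:conjugation}
 \partial_w=e^{w\phi}\circ\partial\circ e^{-w\phi},\qquad
 \bdel_w=e^{w\phi}\circ\bdel\circ e^{-w\phi},
\end{equation}
so $\partial_w$ and $\bdel_w$ commute.

\begin{proposition}\label{prop:Bochner}
For every $w\in\R$, we have
$\bBox_w=\Box_w+(N-2w)(p-q)\id$ on $\A^{p,q}$.
\end{proposition}

\begin{proof}
Since $\theta^\sharp=H$, both $\bar\varepsilon(\theta)^*$ and
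$\{\Lambda,\varepsilon(\theta)\}$ are equal to $\bar\iota(H)$. The
same holds with the factors exchanged. Lemma \ref{lem:Kahler}
therefore gives
\[
 \bdel_w^*=-\{\Lambda,\partial_w\}-(N-2w)\bar\iota(H),\qquad
 \partial_w^*=-\{\Lambda,\bdel_w\}-(N-2w)\iota(H).
\]
The expression
\[
 \{\bdel_w,\{\Lambda,\partial_w\}\}
 =\bdel_w\Lambda\partial_w+\partial_w\Lambda\bdel_w
  +\bdel_w\partial_w\Lambda+\Lambda\partial_w\bdel_w
\]
is symmetric in the commuting operators $\partial_w$ and $\bdel_w$.
It cancels in the difference of the Laplacians, leaving
\begin{equation}\label{eq:difference}
 \bBox_w-\Box_w
 =(N-2w)\bigl(\{\partial_w,\iota(H)\}-\{\bdel_w,\bar\iota(H)\}\bigr).
\end{equation}
Because $D_iH=\partial/\partial x^i$ and $\theta(H)=1$, on $\A^{p,q}$
we have
\[
 \{\partial_w,\iota(H)\}
 =\sum_ix^iD_i
  +\sum_i\varepsilon(\dd x^i)\,
   \iota\Bigl(\frac{\partial}{\partial x^i}\Bigr)+w\id
 =D_H+(p+w)\id.
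\]
In the same way $\{\bdel_w,\bar\iota(H)\}=D_H+(q+w)\id$. Inserting
these two formulas in \eqref{eq:difference} completes the proof.
\end{proof}

\subsection{Harmonic forms and flat cohomology}

\begin{proposition}\label{prop:harmonic}
If a nonzero $a\in\A^{p,q}$ satisfies $\bdel_pa=0$ and
$\bdel_p^*a=0$, then
\[
 \min(p,N-p)\leq q\leq\max(p,N-p).
\]
\end{proposition}

\begin{proof}
The hypotheses give $\bdel_qa=(q-p)\bar\varepsilon(\theta)a$ and
$\bdel_q^*a=(q-p)\bar\iota(H)a$. The operators
$\bar\varepsilon(\theta)$ and $\bar\iota(H)$ are adjoint to each
other, and their anticommutator is the identity. Thus
\[
 (\bBox_qa,a)=\|\bdel_qa\|^2+\|\bdel_q^*a\|^2=(p-q)^2\|a\|^2.
\]
Since $(\Box_qa,a)\geq0$, Proposition \ref{prop:Bochner} with $w=q$
yields $(p-q)^2\geq(N-2q)(p-q)$. This is the inequality
$(p-q)(N-p-q)\leq0$, which says that $q$ lies between $p$ and $N-p$.
\end{proof}

\begin{lemma}\label{lem:complex}
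The complex $(\A^{p,\bullet},\bdel_p)$ is isomorphic to the de Rham
complex of $X$ with coefficients in the flat bundle $\pi^*F_p$.
\end{lemma}

\begin{proof}
A $q$-form on $X$ with values in $\pi^*F_p$ is a
$\Lambda^pV^*$-valued $q$-form $b$ on $\C$ that is equivariant under
$\Gamma\times\langle\tau\rangle$, with $\tau$ acting trivially on the
coefficients. Use $V^*=T_x^*\C$ to view $b$ as a double form. By
\eqref{eq:ordinary}, the de Rham differential becomes $\bdel$. In
terms of pullback of tensors, equivariance becomes $\gamma^*b=b$ for
$\gamma\in\Gamma$ and $\tau^*b=2^pb$. The function $e^{p\phi}$ is
$\Gamma$-invariant and satisfies $\tau^*e^{p\phi}=2^{-p}e^{p\phi}$.
Hence $b\mapsto e^{p\phi}b$ is a bijection onto $\A^{p,q}$. It
intertwines $\bdel$ and $\bdel_p$ by \eqref{eq:conjugation}.
\end{proof}

We use the Hodge theorem in the following standard form
\cite[Section~1.5]{Gilkey}. For an elliptic complex on a closed
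manifold, with any fiber metrics and any smooth positive density,
each cohomology class has a representative annihilated by the
differential and by its formal adjoint. The de Rham complex of a flat
bundle is elliptic, since locally it is a direct sum of copies of the
ordinary de Rham complex.

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
By Lemma \ref{lem:complex}, the Hodge theorem, and Proposition
\ref{prop:harmonic}, the group $H^k(X;\pi^*F_p)$ vanishes unless
\begin{equation}\label{eq:range}
 \min(p,N-p)\leq k\leq\max(p,N-p).
\end{equation}
The K\"unneth formula for $X=M\times S^1$ reads
\[
 H^k(X;\pi^*F_p)\cong H^k(M;F_p)\oplus H^{k-1}(M;F_p).
\]
So if $H^q(M;F_p)\neq0$, then \eqref{eq:range} holds for both $k=q$
and $k=q+1$. This is the assertion.
\end{proof}

\begin{remark}
The argument uses only the properties of $\phi$ stated in Lemma
\ref{lem:potential}. They also hold when $N\phi$ is the Cheng--Yau
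potential. For that choice, the Monge--Amp\`ere equation makes $\mu$ a
constant multiple of the Riemannian density, and the case $w=0$ of
Proposition \ref{prop:Bochner} is Akagawa's identity after rescaling
$g$ by $N$. Taking $w=0$ instead of $w=q$ in the proof of Proposition
\ref{prop:harmonic} gives $p^2\geq N(p-q)$, that is,
$q\geq p(N-p)/N$. This accounts for the range obtained in \cite{Tam}.
\end{remark}

\section{The Euler characteristic in even dimension}\label{sec:euler}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
Take $N=2m+1$ and $p=m$ in Theorem \ref{thm:vanishing}. Then
$H^q(M;F_m)=0$ for every $q\neq m$. Fix a triangulation of $M$ with
$c_q$ simplices of dimension $q$. The simplicial cochain complex with
coefficients in $F_m$ computes $H^\bullet(M;F_m)$ and has dimension
$c_q\rank F_m$ in degree $q$. Therefore
\[
 (-1)^m\dim_\R H^m(M;F_m)
 =\sum_q(-1)^qc_q\rank F_m
 =\binom{2m+1}{m}\chi(M),
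\]
which is \eqref{eq:chi}. For $m=2$ the binomial coefficient is $10$.
\end{proof}

\end{document}
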